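\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title{Scattering for a Defocusing Energy Subcritical Wave Equation on $\R^3$ without Symmetry, Weights or A Priori Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_t^2u-\Delta u=-|u|^{p-1}u$ on $\R^3$ with $19/4\le p<5$. We prove that every solution with data in $(\dot H^{1/2}\times\dot H^{-1/2})\cap(\dot H^1\times L^2)$ scatters. The data may be large and non-radial, no spatial decay is imposed, and the critical Sobolev norm is not assumed to stay bounded. We also prove that every finite-energy solution scatters away from frequency zero. The main tool is a monotonicity formula for a bilinear expression in the stress-energy tensor.
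\end{abstract}

\section{Introduction}

\paragraph{Bounded solutions} Let $3<p<5$ and consider real solutions of
\[
\partial_t^2u-\Delta u=-|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).\qquad (CP)
\]
Write $\HH^s=\dot H^s\times\dot H^{s-1}(\R^3)$. The scale-invariant space is $\HH^{s_p}$, where $s_p=\frac32-\frac2{p-1}$. All solutions with data in $\HH^{s_p}$ are conjectured to scatter.

Shen \cite{shen13} proved scattering for radial solutions that stay bounded in $\HH^{s_p}$. In \cite{shen15} he allowed a variable coefficient in the nonlinearity and showed that a bounded radial solution can fail to scatter only if a stationary solution exists. Dodson, Lawrie, Mendelson and Murphy \cite{dlmm} removed the radial assumption for (CP). What is left of the conjecture is therefore to exclude growth of the critical norm.

\paragraph{Unconditional results} For radial data Dodson \cite{dodsonradial} proved the conjecture. For large non-radial data, the scattering theorems known to us all require decay in space. The conformal method \cite{strauss,gvconf} uses a finite energy with weight $|x|^2$. Yang \cite{yang} lowered the weight, and Shen \cite{shen19} reached $|x|^\gamma$ with $\gamma>(5-p)/2$. Without weights, Shen \cite{shen20} proved that finite-energy solutions scatter outside light cones, and Dodson \cite{dodsonbesov} proved global existence in a critical Besov space.

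For Schr\"odinger and Klein--Gordon equations, scattering in $H^1$ is classical \cite{gvnls,brenner}. There the conserved quantities control low frequencies. For (CP) they do not.

\paragraph{Topic of this work} We prove scattering in an unweighted Sobolev space. Let $\mathbf S_L(t)$ be the free propagator.

\begin{theorem}\label{main}
Let $19/4\le p<5$ and $(u_0,u_1)\in\HH^{1/2}\cap\HH^1$. Then the solution of (CP) belongs to $L^{2(p-1)}(\R\times\R^3)$, and there are $(u_0^\pm,u_1^\pm)\in\HH^{1/2}\cap\HH^1$ such that
\[
\lim_{t\to\pm\infty}\big\|(u(t),\partial_tu(t))-\mathbf S_L(t)(u_0^\pm,u_1^\pm)\big\|_{\HH^s}=0,\qquad \tfrac12\le s\le1.
\]
In particular the critical norm of $u$ is bounded.
\end{theorem}

If only the energy is finite, the sole possible obstruction to scattering is an escape of energy to frequency zero.

\begin{theorem}\label{second}
Let $19/4\le p<5$ and let $u$ be a finite-energy solution of (CP). There are $(u_0^\pm,u_1^\pm)\in\HH^1$ such that for every $K>0$
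\[
\lim_{t\to\pm\infty}\big\|(1-P_{\le K})\big[(u(t),\partial_tu(t))-\mathbf S_L(t)(u_0^\pm,u_1^\pm)\big]\big\|_{\HH^1}=0.
\]
\end{theorem}

\begin{remark}
The range of $p$ does not depend on the size of the data. On the other hand, we do not prove the full conjecture: our data lie in a proper subspace of $\HH^{s_p}$, and we do not reach $3<p<19/4$. The monotonicity formula holds for all $3<p<5$. The restriction on $p$ comes from the exponents in Sections 4 and 5.
\end{remark}

\subsection{Main Idea}

The danger is that a long-lived, low-frequency part of the solution keeps absorbing energy from waves arriving from far away. We exclude this in three steps.

\paragraph{Counting concentrations} We bound the total time during which some ball carries a given invariant mass. This is an interaction estimate in the spirit of \cite{ckstt}. Serre \cite{serre} observed that the stress-energy tensor of a wave is not positive semi-definite, which obstructs such estimates. We show that the defocusing term makes its averages positive up to a subcritical error. We then run a monotonicity argument modelled on that for stationary varifolds \cite{allard}. The scale depends on time, as in Dodson's work \cite{dodsonmass}.

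\paragraph{Bounds at each frequency} We regard $|u|^{p-1}$ as a potential and control it by the energy flux through light cones. Flux was used to bound Duhamel integrals in \cite{tao,kv}; here it enters a weighted $TT^*$ estimate. The potential is perturbative except at the times counted in the first step. This yields global space-time bounds at every frequency. A frequency recursion with a similar purpose appears in \cite{suzhao} for the Schr\"odinger equation.

\paragraph{Induction towards frequency zero} We apply the conformal identity to $P_{\le K}u$, cut off to $|x|\le3t$. The incoming energy at frequencies below $K$ is a small multiple of $K$, because the data lie in $\HH^{1/2}$. The commutator, estimated as in the $I$-method \cite{ckstt}, is $O(K^{1.04})$. This allows us to lower $K$ at the rate $t^{-1/2}$.

\subsection{Structure of this paper}
Section 2 collects notation and standard facts. Sections 3, 4 and 5 carry out the three steps, and Theorem \ref{second} is proved at the end of Section 4. Section 6 completes the proof of Theorem \ref{main}.

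\section{Preliminary Results}

\subsection{Notations}
We put
\[
d=5-p,\qquad \kappa=\frac d{p-1},\qquad F(u)=|u|^{p-1}u,\qquad G(u)=\frac{|u|^{p+1}}{p+1},
\]
and $\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$. The energy and momentum densities are $e=\frac12|\partial u|^2+G(u)$ and $\mathbf j=-u_t\nabla u$. Constants may depend on $p$. The energy is not scale invariant, so after rescaling \emph{we always assume $\int e\,dx\le1$.}

The frequencies $K,L,M,N$ are dyadic. The multiplier $P_{\le M}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le M$ and to $0$ for $|\xi|\ge2M$. We set $P_M=P_{\le M}-P_{\le M/2}$, $u_{\le M}=P_{\le M}u$, $u_M=P_Mu$ and $u_{\le\infty}=u$. Any smooth multiplier adapted to an annulus $|\xi|\sim N$ is denoted by $\tilde P_N$. Finally $\omega_M(x)=M^3(1+M|x|)^{-4}$.

\subsection{Local Theory}
We use the following consequences of the Strichartz estimates; see \cite{gvstr,ls} and \cite[Section 2]{shen19}. Finite-energy solutions are global. They satisfy $F(u)\in L^1L^2$ and $u\in S:=L^{2(p-1)}_{t,x}$ on bounded time intervals. They are limits of smooth solutions, which justifies the identities below.

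For $\frac12\le s\le1$ the fractional chain rule gives
\[
\||\nabla|^{s-1/2}F(u)\|_{L^{4/3}_{t,x}}\lesssim\|u\|_S^{p-1}\||\nabla|^{s-1/2}u\|_{L^4_{t,x}}.
\]
Hence a solution with data in $\HH^{1/2}\cap\HH^1$ and finite global $S$ norm scatters in each of these $\HH^s$. If the data have size $\delta\ll1$ in $\HH^{1/2}\cap\HH^1$, then all Strichartz norms at these regularities are $O(\delta)$.

\subsection{Energy Flux}
For $|n|\le1$ the dominant energy condition gives $e-n\cdot\mathbf j\ge0$ and
\begin{equation}\label{dec}
\int_{B(x,R)}(e-n\cdot \mathbf j)(t_0)\le\int_{B(x,R+|t-t_0|)}(e-n\cdot \mathbf j)(t).
\end{equation}
The flux identity gives
\begin{equation}\label{flux}
\int_{|y|\le R}|u(t\pm|y|,x+y)|^{p+1}dy\lesssim\int_{B(x,2R)}e(t).
\end{equation}
Let $\|f\|_c$ be the supremum over $(t,x)$ and both signs of $\|f(t\pm|y|,x+y)\|_{L^{p+1}_y}$. This norm is translation invariant, and $\|u\|_c\lesssim1$.

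\subsection{Control of Amplitudes by Two Derivatives}
\begin{lemma}\label{amp}
Let $\Omega$ be a cylinder foliated by parallel discs of radius $r$, or $\R^3$ foliated by the spheres $|x|=r$. Let $\nabla'$ be the gradient along the leaves, and put
\[
\eta=\int_\Omega\big(|\nabla'f|^2+r^{-2}f^2+|f|^{p+1}\big).
\]
With $\eps=10^{-4}$, the average of $|f|$ over any ball of radius $\rho$ in $\Omega$ is $O(\rho^{-1/2-\kappa\eps}\eta^{1/2-\eps})$.
\end{lemma}
\begin{proof}
Let $b=\frac{p-1}{2\eps}$ and $s=\frac{p+1}b$. On each leaf the Gagliardo--Nirenberg inequality gives
\[
\|f\|_b\lesssim(\|\nabla'f\|_2+r^{-1}\|f\|_2)^{1-s}\|f\|_{p+1}^s.
\]
Put $1/b_1=\frac{1-s}2+\frac s{p+1}=\frac12-\eps$. By H\"older's inequality across the leaves, $\|f\|_{L^{b_1}L^b}\lesssim\eta^{1/b_1}$. The ball meets an interval of leaves of length at most $2\rho$, each in area $O(\rho^2)$. So the average is $O(\rho^{-1/b_1-2/b}\eta^{1/b_1})$.
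\end{proof}

\subsection{Conformal Energy}
Let $g$ have compact spatial support, and define
\begin{gather*}
\mathbf Vg=(t^2+|x|^2)g_t+2tx\cdot\nabla g+2tg,\\
\mathcal Q[g]=\int\Big[(t^2+|x|^2)\big(\tfrac12|\partial g|^2+G(g)\big)+2tg_t\,x\cdot\nabla g+2tgg_t-g^2\Big]dx.
\end{gather*}
Let $\Gamma$ range over the fields $t\partial_t+x\cdot\nabla$, $t\partial_i+x_i\partial_t$ and $x_i\partial_k-x_k\partial_i$. By \cite[Section 6.3]{hormander},
\begin{equation}\label{coercive}
\mathcal Q[g]\sim\|g\|_2^2+\sum_\Gamma\|\Gamma g\|_2^2+\int(t^2+|x|^2)G(g).
\end{equation}
If $\Box g+F(g)=f$, then
\begin{equation}\label{conf}
\frac d{dt}\mathcal Q[g]=\int f\,\mathbf Vg-2(p-3)t\int G(g).
\end{equation}
Suppose $t>0$ and $g$ is supported in $|x|\le3t$. Then $\|\mathbf Vg\|_2\lesssim t\,\mathcal Q[g]^{1/2}$. The angular gradient of $g$ is bounded by $t^{-1}\sum|\Gamma g|$, and so is the full gradient in $|x|\le t/2$. Together with Hardy's inequality, this shows that the quantity $\eta$ of Lemma \ref{amp}, for the spherical foliation, is $O(t^{-2}\mathcal Q[g])$.

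\section{A Monotonicity Formula}

In this section $3<p<5$. For a ball $B$ let $E_B=\int_Be$ and $\mathbf p_B=\int_B\mathbf j$.

\begin{proposition}\label{count}
There is $C_0\ge1$ with the following property. Let $0<\mu\le1$ and $R\ge C_0\mu^{-4/\kappa}$. Then the set of times at which $E_B^2-|\mathbf p_B|^2\ge\mu^2$ for some ball $B$ of radius $R$ has measure $O(R\mu^{-2})$.
\end{proposition}

\subsection{Positivity of the Averaged Tensor}
Put $\mathcal L=u_t^2-|\nabla u|^2-2G(u)$. Define a symmetric $4\times4$ matrix by
\[
\T^{00}=e,\qquad \T^{0i}=\mathbf j_i,\qquad \T^{ik}=\partial_iu\,\partial_ku+\tfrac12\delta_{ik}\mathcal L.
\]
Its rows are divergence free in $\R^4$, and $|\T|\lesssim e$. Traces and products below are Euclidean, and $\tr'$ is the trace of the spatial block. For $Z=(Z_0,Z')$, direct computation and the equation give
\begin{gather}
\T(Z,Z)=(Z_0u_t-Z'\cdot\nabla u)^2+\tfrac12(|Z'|^2-Z_0^2)\mathcal L,\label{TZ}\\
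\mathcal L=\tfrac12\Box(u^2)+(p-1)G(u),\qquad \tr'\T=e+\tfrac12\Box(u^2)+(p-3)G(u).\label{lag}
\end{gather}

Let $\varphi$ be the Bessel kernel on $\R^4$ with $(1-\Delta_{\R^4})^4\varphi=\delta$. It is a constant multiple of $|X|^2K_2(|X|)$. Thus it is positive, decays exponentially, has integral one, and satisfies $|\nabla^2\varphi|\lesssim\varphi$. A subscript $\rho$ denotes convolution with $\rho^{-4}\varphi(\cdot/\rho)$.

\begin{lemma}\label{positive}
If $C$ is large, the matrix $A=\T_\rho+C\min\{\rho^{-3-\kappa},e_\rho\}I$ is positive semi-definite and satisfies $\tr'A\ge A^{00}$.
\end{lemma}
\begin{proof}
We have $|(\Box u^2)_\rho|\lesssim\rho^{-2}(u^2)_\rho$. For every $c>0$, Young's inequality gives $\rho^{-2}u^2\le cG(u)+C_c\rho^{-3-\kappa}$. By \eqref{lag}, both $\mathcal L_\rho$ and $\tr'\T_\rho-e_\rho$ are at least $-C\rho^{-3-\kappa}$. Trivially they are also at least $-Ce_\rho$. By \eqref{TZ} this settles the directions with $|Z'|\ge|Z_0|$. If $|Z'|\le|Z_0|$, then $\T(Z,Z)\ge0$ pointwise by the dominant energy condition.
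\end{proof}

\subsection{A Bilinear Form}
For symmetric matrices define
\[
\Theta(A,A')=A\tr A'+A'\tr A-AA'-A'A,\qquad \Lambda=\tfrac12\tr\Theta.
\]
If $A=a\otimes a$ and $A'=b\otimes b$, then $\Theta$ is $|a\wedge b|^2$ times the orthogonal projection onto the span of $a$ and $b$. By bilinearity,
\begin{equation}\label{theta}
0\le\Theta(A,A')\le\Lambda(A,A')\,I\qquad\text{whenever }A,A'\ge0.
\end{equation}
Below, $X=(t,x)$ and $Y$ range over $\R^4$, and $z=X-Y$. We write $\Theta_\T=\Theta(\T(X),\T(Y))$, and define $\Lambda_\T$, $\Theta_A$, $\Lambda_A$ likewise. Put
\[
\alpha_r(z)=r^{-2}\big(1+|z|^2/r^2\big)^{-4}.
\]
Let $\sigma(t)>0$ be integrable, with $|\sigma^{(k)}|\lesssim r^{-k}\sigma$ for $k\le16$. Set
\[
\Phi=\iint\sigma\alpha_r\Lambda_\T,\qquad \tilde\Phi=\iint\sigma\alpha_r\Lambda_A\ge0,\qquad \mathrm{Err}=\rho^{-3-\kappa}r^2\|\sigma\|_1.
\]

\begin{lemma}\label{deconv}
Let $\rho\le r$. Let $\mathsf M(X,Y)$ be a symmetric matrix field whose derivatives of order $k\le16$ are $O(r^{-k}\sigma\alpha_r)$. Then
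\[
\iint\mathsf M:\Theta_\T=\iint\mathsf M:\Theta_A+O\big((\rho/r)^2\tilde\Phi+\mathrm{Err}\big).
\]
In particular, there is $c_0>0$ such that $\tilde\Phi\le2\Phi+C\,\mathrm{Err}$ whenever $\rho\le c_0r$.
\end{lemma}
\begin{proof}
Write $\T=(1-\rho^2\Delta_{\R^4})^4\T_\rho$ in both variables and integrate by parts. This replaces $\T$ by $\T_\rho$ and changes $\mathsf M$ by $O((\rho/r)^2\sigma\alpha_r)$. Replacing $\T_\rho$ by $A$ costs at most
\[
C\rho^{-3-\kappa}\iint\sigma\alpha_r\big(e_\rho(X)+e_\rho(Y)\big)\lesssim \mathrm{Err}.
\]
Now use \eqref{theta}. For the last assertion take $\mathsf M=\frac12\sigma\alpha_rI$.
\end{proof}

Let $g_r=-\frac16(1+|z|^2/r^2)^{-3}$, so that $\nabla g_r=\alpha_rz$. Differentiation gives
\begin{equation}\label{algebra}
(r\partial_r\alpha_r)\Lambda+\nabla^2g_r:\Theta=\frac{8\alpha_r}{r^2+|z|^2}\big(|z|^2\Lambda-\Theta(z,z)\big).
\end{equation}
For positive semi-definite arguments the right side is nonnegative, by \eqref{theta}.

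In $\nabla^2g_r:\Theta_\T$, any term in which a derivative is contracted with $\T(Y)$ integrates to zero in $Y$. In the one remaining term we integrate by parts twice in $X$. This gives
\begin{equation}\label{switch}
\iint\sigma\,\nabla^2g_r:\Theta_\T=\iint\sigma''(t)\,g_r(z)\,e(X)\tr\T(Y)=O(r\|\sigma''\|_1).
\end{equation}

\subsection{Proof of Proposition \ref{count}}
Let $t_1,\dots,t_n$ be $R$-separated times in the set, with corresponding balls $B(x_i,R)$. It suffices to show $n\lesssim\mu^{-2}$. Fix $D\ge\max|t_i|+R^2$. For $R\le r\le D$ choose
\begin{gather*}
\tau=\min\{r^{1+\kappa/2},D\},\qquad \rho=c_0r(R/r)^{\kappa/10},\\
\psi(t)=\sum_{i=1}^n\frac1{1+(t-t_i)^2/\tau^2},\qquad \sigma=\frac1{1+t^2/D^2}\cdot\frac\psi{1+\psi}.
\end{gather*}
Then $r\partial_r\sigma\ge0$ and $\|\sigma\|_1\lesssim\min\{n\tau,D\}$. The $k$-th time derivatives of $\sigma$ and of $r\partial_r\sigma$ are $O(\tau^{-k}\sigma)$.

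Differentiate $\Phi=\Phi(r)$, which does not involve $\rho$, and use \eqref{algebra} and \eqref{switch}. We get $r\Phi'=\iint\mathsf M:\Theta_\T+O(r\|\sigma''\|_1)$, where
\[
\mathsf M=\tfrac12(r\partial_r\sigma)\alpha_rI+\frac{8\sigma\alpha_r}{r^2+|z|^2}\big(\tfrac12|z|^2I-z\otimes z\big).
\]
Since $\mathsf M:\Theta_A\ge0$, Lemma \ref{deconv} yields the monotonicity formula
\[
r\Phi'\ge-C(\rho/r)^2\Phi-C\big(\mathrm{Err}+r\|\sigma''\|_1\big).
\]
By our choices,
\[
\mathrm{Err}\lesssim nr^{-\kappa/2}(r/R)^{2\kappa/5},\qquad r\|\sigma''\|_1\lesssim nr^{-\kappa/2}+r/D,\qquad\int_R^D(\rho/r)^2\,\frac{dr}r\lesssim1.
\]
Also $|\Phi(D)|\lesssim\|\sigma\|_1/D\lesssim1$. Gronwall's inequality and Lemma \ref{deconv} give
\begin{equation}\label{upper}
\tilde\Phi(R)\lesssim1+nR^{-\kappa/2}.
\end{equation}

For a lower bound, write
\[
\Lambda(A,A')=\sum_{0\le i<k\le3}(A_{ii}A'_{kk}+A_{kk}A'_{ii}-2A_{ik}A'_{ik}).
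\]
Each summand is nonnegative. Keeping those with $i=0$ and using Lemma \ref{positive}, we find
\[
\Lambda_A\ge2\big(e_\rho(X)e_\rho(Y)-\mathbf j_\rho(X)\cdot\mathbf j_\rho(Y)\big).
\]
The bracket is an average of the nonnegative function $\mathsf D=e(X)e(Y)-\mathbf j(X)\cdot\mathbf j(Y)$. At $r=R$ we have $\rho=c_0R$, and $\sigma\gtrsim1$ for $|t-t_i|\le2R$. Hence
\[
\tilde\Phi(R)\gtrsim R^{-2}\sum_i\iint_{\Omega_i\times\Omega_i}\mathsf D,\qquad\Omega_i=[t_i-R,t_i+R]\times B(x_i,2R).
\]
By \eqref{dec}, the energy-momentum vector of any time slice of $\Omega_i$ is that of $B(x_i,R)$ at time $t_i$ plus a future-directed causal vector. The Lorentz product of two future-directed causal vectors is nonnegative. So any two slices contribute at least $\mu^2$, and $\tilde\Phi(R)\gtrsim n\mu^2$.

If $C_0$ is large, the last term of \eqref{upper} can be absorbed, and $n\lesssim\mu^{-2}$ follows. \qed

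\section{Global Bounds at Each Frequency}

From now on $0<d\le1/4$. We fix
\[
\vartheta=0.51,\qquad \beta=p-1-\vartheta(p+1)=0.94-0.49d,\qquad\nu=\frac{0.245\,d}\beta,\qquad q=2.001.
\]
We will use the following facts:
\begin{equation}\label{numbers}
\beta\ge0.8175,\quad\tfrac\beta2=0.47-\beta\nu,\quad\beta\nu<0.062,\quad\nu<0.07493,\quad\tfrac{4\nu}\kappa<4.496.
\end{equation}

\subsection{A Weighted Estimate}
For $h\ge0$ and $0<\ell\le\infty$ define
\begin{gather*}
[h]_\ell=\sup_{t,x,\pm}\Big(\int_{|y|\le\ell}h(t\pm|y|,x+y)^{1/\vartheta}dy\Big)^\vartheta,\\
\NN_N(h)=N^{0.53}\sum_{k\ge0}2^{-0.02k}[h]_{2^k/N}.
\end{gather*}
By the definition of $\beta$,
\begin{equation}\label{global}
\NN_N(h)\lesssim N^{0.53}[h]_\infty,\qquad[\,|f|^{p-1}]_\infty\le\|f\|_{L^\infty_{t,x}}^\beta\|f\|_c^{p-1-\beta}.
\end{equation}
On a time interval $J$ put
\[
\|f\|_{X_N}=\|f\|_{L^\infty L^2}+N^{\frac1q-\frac32}\|f\|_{L^qL^\infty}+\sup_h\NN_N(h)^{-1/2}\|h^{1/2}f\|_{L^2_{t,x}}.
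\]
This norm is invariant under spatial translations.

\begin{lemma}\label{kato}
We have $\|e^{\pm it|\nabla|}\tilde P_Nf_0\|_{X_N}\lesssim\|f_0\|_2$. If $|f|\le h^{1/2}g$ and $t_0\in J$, then
\[
\Big\|\int_{t_0}^te^{\pm i(t-s)|\nabla|}\tilde P_Nf(s)\,ds\Big\|_{X_N}\lesssim\NN_N(h)^{1/2}\|g\|_{L^2_{t,x}}.
\]
\end{lemma}
\begin{proof}
The kernel of $e^{\pm is|\nabla|}\tilde P_N$ is bounded by
\[
CN^3(1+N|s|)^{-1}\big(1+N\big||s|-|y|\big|\big)^{-4}.
\]
Let $\mathcal T$ be space-time convolution with this kernel, possibly restricted to $s>0$ or to $s<0$. With a smooth dyadic partition write $\mathcal T=\sum\mathcal T_\ell$ over $\ell=2^k/N$, $k\ge0$. The kernel of $\mathcal T_\ell$ is supported in $|(s,y)|\le\ell$, and in $|(s,y)|\ge\ell/4$ if $k\ge1$.

Plancherel's theorem in space gives $\|\mathcal T_\ell\|_{L^2\to L^2}\lesssim\ell$. The kernel of $\mathcal T_\ell$ is bounded by $CN^2\ell^{-1}(1+N||s|-|y||)^{-3}$. This is a superposition, of total mass $O(N/\ell)$, of integrals over truncated cones. Schur's test therefore gives
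\[
\|h_1^{1/(2\vartheta)}\mathcal T_\ell\, h_2^{1/(2\vartheta)}\|_{L^2\to L^2}\lesssim(N/\ell)\big([h_1]_\ell[h_2]_\ell\big)^{1/(2\vartheta)}.
\]
By Stein's interpolation theorem,
\[
\|h_1^{1/2}\mathcal T_\ell h_2^{1/2}\|_{L^2\to L^2}\lesssim N^\vartheta\ell^{1-2\vartheta}\big([h_1]_\ell[h_2]_\ell\big)^{1/2}.
\]
Summing and using the Cauchy--Schwarz inequality,
\[
\|h_1^{1/2}\mathcal Th_2^{1/2}\|_{L^2\to L^2}\lesssim\big(\NN_N(h_1)\NN_N(h_2)\big)^{1/2}.
\]
This is the weighted part of the inhomogeneous estimate. By $TT^*$ it also gives the homogeneous weighted estimate and its dual, hence the $L^\infty L^2$ bound. The $L^qL^\infty$ bounds follow from the Strichartz estimate and the Christ--Kiselev lemma \cite{ck}, since $q>2$.
\end{proof}

\subsection{Decomposition of the Nonlinearity}
Define
\begin{gather*}
D_M=F(u_{\le M})-F(u_{\le M/2}),\qquad U_M=\omega_M*|u_{\le2M}|,\\
\tilde u_M=\omega_M*|u_M|,\qquad Y_J(M)=\|\partial u_M\|_{X_M(J)}.
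\end{gather*}
Then $F(u)=\sum_MD_M$ in $L^{(p+1)/p}_x$. Moreover $U_M\lesssim M^{1/2}$, $\|U_M\|_c\lesssim1$, and
\begin{equation}\label{um}
\|\tilde u_M\|_{L^\infty L^2}\lesssim M^{-1},\qquad\|h^{1/2}\tilde u_M\|_{L^2(J\times\R^3)}\lesssim\NN_M(h)^{1/2}M^{-1}Y_J(M).
\end{equation}

\begin{lemma}\label{tail}
Pointwise, $|D_M|\lesssim U_M^{p-1}\tilde u_M$. If $M\le N$, then $|\tilde P_ND_M|\lesssim(M/N)^{p-1}U_M^{p-1}\tilde u_M$.
\end{lemma}
\begin{proof}
Write $D_M=u_M\int_0^1F'(f_s)\,ds$ with $f_s=u_{\le M/2}+su_M$. We have $|\nabla^kf_s|\lesssim M^kU_M$ and $|\nabla^ku_M|\lesssim M^k\tilde u_M$. Both majorants change by at most a factor $(1+M|y|)^4$ under translation by $y$.

The function $F'$ is homogeneous of degree $p-1$, and its third derivative is H\"older continuous of order $p-4$. So $D_M(x+y)$ differs from its cubic Taylor polynomial at $x$ by at most
\[
C(M|y|)^{p-1}(1+M|y|)^C\,U_M^{p-1}(x)\tilde u_M(x).
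\]
All moments of the kernel of $\tilde P_N$ vanish, and the claim follows.
\end{proof}

\subsection{Good and Bad Times}
We choose three constants in order: a small $\eps_0$, fixed in Proposition \ref{freq}; then $M_0\ge1$ with $M_0^{-\beta\nu}\le\eps_0$; then a large $C_1$.

\begin{definition}
For $M<M_0$ let $R=C_1M^{-9/2}$ and $\mathcal E(t,x)=\int_{B(x,5R)}e(t)$. A time $t$ is \emph{$M$-good} if $U_M^\beta\,\mathcal E^\vartheta\le\eps_0M^{0.47}$ at every $x$, and \emph{$M$-bad} otherwise. For $M\ge M_0$ all times are $M$-good.
\end{definition}

Since $\mathcal E\le1$, a time is $M$-good whenever
\begin{equation}\label{suff}
\|U_M(t)\|_\infty\le\eps_0^{1/\beta}M^{1/2+\nu}.
\end{equation}

\begin{lemma}\label{goodbad}
(a) Let $h$ be the restriction of $U_M^{p-1}$ to the $M$-good times. Then
\[
\NN_N(h)\lesssim\eps_0M\max\{(N/M)^{0.53},(N/M)^{0.51}\},
\]
with a constant independent of $\eps_0$.

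(b) The set of $M$-bad times has measure $O(M^{-4.65})$.
\end{lemma}
\begin{proof}
(a) By \eqref{global}, $[h]_\infty\lesssim M^{\beta/2}=M^{0.47-\beta\nu}$. This suffices for $M\ge M_0$.

Let $M<M_0$, and consider a cone truncated at radius $R$ with vertex $(t_0,x_0)$. Choose a point $(t_1,x_1)$ on it, at a good time, where $U_M$ is at least half its supremum over such points. We have $U_M\lesssim\omega_M*|u|$, and $\omega_M$ has mass $O((MR)^{-1})$ outside $B(0,R)$. By \eqref{flux} and \eqref{dec}, the integral of $U_M^{p+1}$ over the truncated cone is at most
\[
C\int_{B(x_0,3R)}e(t_0)+C(MR)^{-p-1}\lesssim\mathcal E(t_1,x_1)+(MR)^{-p-1}.
\]
Hence $[h]_R\lesssim\eps_0M^{0.47}+M^{\beta/2}(MR)^{-1}$. Now use
\[
\NN_N(h)\lesssim N^{0.53}\big([h]_R+(NR)^{-0.02}[h]_\infty\big).
\]
For large $C_1$ we have $M^{\beta/2}(MR)^{-0.02}=C_1^{-0.02}M^{0.54-\beta\nu}\le\eps_0M^{0.47}$, and (a) follows.

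(b) Here constants may depend on $\eps_0$ and $M_0$. Until the last line they do not depend on $C_1$. Suppose goodness fails at $(t,x)$. Since $\vartheta/\beta>1/2$,
\[
U_M(t,x)\gtrsim M^{1/2+\nu}\mathcal E^{-1/2}.
\]
Let $B=B(x,5R)$, and take a unit vector $n$ with $n\cdot\mathbf p_B=|\mathbf p_B|$. Then
\[
\eta:=E_B-|\mathbf p_B|\ge\int_B\big(\tfrac12|\nabla_{n^\perp}u|^2+G(u)\big).
\]
Apply Lemma \ref{amp} to the cylinder with centre $x$, axis $n$, and radius and half-height $2R$, using $R^{-2}u^2\lesssim|u|^{p+1}+R^{-3-\kappa}$. Summing over dyadic balls about $x$ gives
\[
U_M(t,x)\lesssim M^{1/2}\big[(\eta+R^{-\kappa})^{1/2-\eps}+(MR)^{-1}\big].
\]
For large $C_1$ the terms involving $R$ are small compared with $M^\nu$. Therefore $(\eta\mathcal E)^{1/2-\eps}\gtrsim M^\nu$. It follows that
\[
E_B^2-|\mathbf p_B|^2\ge\eta\mathcal E\ge\mu^2,\qquad\text{where }\mu=cM^{\nu/(1-2\eps)}.
\]
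By \eqref{numbers}, $5R\ge C_0\mu^{-4/\kappa}$ for large $C_1$, and $\mu^{-2}\lesssim M^{-0.15}$. Proposition \ref{count} gives (b).
\end{proof}

\subsection{The Global Estimate}
\begin{proposition}\label{freq}
Let $J$ be any interval and $0<K_*\le M_0$. Suppose all times in $J$ are $M$-good for every $M>K_*$. Then
\[
Y_J(N)\lesssim1+K_*^{1.48}N^{-3.4}\qquad\text{for all }N.
\]
The hypothesis always holds with $K_*=M_0$.
\end{proposition}
\begin{proof}
We may assume $J$ compact. Then $\sup_NY_J(N)<\infty$, because $F(u)\in L^1L^2(J\times\R^3)$. Put
\[
\gamma(M,N)=(M/N)^{3.48}\ \text{ for }M\le N,\qquad\gamma(M,N)=(N/M)^{1/4}\ \text{ for }M\ge N.
\]
In Duhamel's formula for $\partial u_N$, split each $D_M$ according to $M$-good and $M$-bad times. Let $h$ be the corresponding restriction of $U_M^{p-1}$. By Lemmas \ref{kato} and \ref{tail}, each part contributes at most
\begin{equation}\label{piece}
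C\min\{1,(M/N)^{p-1}\}\,\NN_N(h)^{1/2}\|h^{1/2}\tilde u_M\|_{L^2_{t,x}}.
\end{equation}
For the good part, \eqref{um} and Lemma \ref{goodbad}(a) bound this by $C\eps_0\gamma(M,N)Y_J(M)$.

For the bad part we use \eqref{global}, $h\lesssim M^{(p-1)/2}$ and Lemma \ref{goodbad}(b). This gives
\[
C\gamma(M,N)M^{0.5-0.3725d}M^{-2.325}\lesssim\gamma(M,N)M^{-1.92}.
\]
Thus, with $C$ independent of $\eps_0$,
\[
Y_J(N)\le C+C\eps_0\sum_M\gamma(M,N)Y_J(M)+C_{\eps_0}\sum_{M\le K_*}\gamma(M,N)M^{-1.92}.
\]
Let $b(N)=1+K_*^{1.48}N^{-3.4}$. Then $\sum_M\gamma(M,N)b(M)\lesssim b(N)$, and $M^{-1.92}\le b(M)$ for $M\le K_*$. Divide by $b(N)$, take the supremum over $N$, and fix $\eps_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Take $h=U_M^{p-1}$ in \eqref{piece}. By \eqref{global}, \eqref{um} and Proposition \ref{freq}, the result is at most
\[
C\gamma(M,N)M^{-\beta\nu}(1+M^{-3.4}).
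\]
This is summable over all $M$ and all $N\ge K$. By dominated convergence, the Duhamel integral for $(1-P_{\le K})\mathbf S_L(-t)(u,u_t)(t)$ converges in $\HH^1$ as $t\to\pm\infty$. Since $K$ is arbitrary and the energy is bounded, the limits come from a single element of $\HH^1$ in each time direction.
\end{proof}

\section{Decay of the Conformal Energy at Low Frequencies}

Let $u$ be as in Theorem \ref{main}, and let $t>0$. Fix $\chi_0\in C_c^\infty(B(0,3))$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B(0,2)$. Put $\chi=\chi_0(x/t)$. For $K\le\infty$ define
\begin{gather*}
Q_K(t)=t^{-2}\mathcal Q[\chi u_{\le K}],\\
O_K(t)=\int_{|x|\ge2t}\big(\tfrac12|\partial u_{\le K}|^2+G(u_{\le K})\big)+\|u_{\le K}\|_{L^6(|x|\ge2t)}^2 .
\end{gather*}

\subsection{The Exterior Region}
Write $v=u_{\le K}$ and $P=P_{\le K}$. Then
\begin{equation}\label{eqg}
\Box(\chi v)+F(\chi v)=f_K-\chi\big(PF(u)-F(v)\big),
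\end{equation}
where $f_K=[\Box,\chi]v+F(\chi v)-\chi F(v)$ is supported in $2t\le|x|\le3t$.

Given a small $\delta>0$, choose $R_0$ so that $(1-\chi_0(x/R_0))(u_0,u_1)$ has norm at most $\delta$ in $\HH^{1/2}\cap\HH^1$. Let $u^\flat$ be the solution with these data. For $t\ge6R_0$, the difference $u-u^\flat$ is supported in $|x|\le3t/2$.

Let $K\le1$. In $|x|\ge2t$ we may replace $v$ by $Pu^\flat$, with an error $O_k((Kt)^{-k})$ in all the norms concerned, for every $k$. By Bernstein's inequality and the Strichartz bounds at regularity $1/2$,
\[
\|\partial Pu^\flat\|_2\lesssim\delta K^{1/2},\quad\|Pu^\flat\|_{p+1}^{p+1}\lesssim\delta^2K^{p-2},\quad\|Pu^\flat\|_{L^pL^{2p}}^p\lesssim\delta K^{p-5/2}.
\]
Hence, for any fixed $B\ge2$ and for $t,T\ge\max\{6R_0,B^{-2}K^{-2}\}$,
\begin{equation}\label{ext}
O_K(t)\le C\delta^2K+C_BK^2,\qquad\|f_K\|_{L^1L^2([T,B^2T])}\lesssim_B\delta K^{1/2}+K.
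\end{equation}

For $K=\infty$ the last term of \eqref{eqg} is absent. In this case $O_\infty\lesssim\delta^2$ and $\|f_\infty\|_{L^1L^2([T,2T])}\lesssim\delta$ for large times. By \eqref{conf}, $\frac d{dt}\mathcal Q[\chi u]^{1/2}\lesssim t\|f_\infty\|_2$. So $\limsup Q_\infty\lesssim\delta^2$. As $\delta$ is arbitrary,
\begin{equation}\label{base}
Q_\infty(t)+O_\infty(t)\to0\qquad\text{as }t\to\infty.
\end{equation}

\begin{lemma}\label{compare}
If $M\le K/2$, then $Q_M\lesssim Q_K+O_K+(Mt)^{-2}$. If $M\le\min\{K/4,M_0\}$, then $U_M\lesssim M^{1/2}(Q_K+O_K)^{0.499}$.
\end{lemma}
\begin{proof}
Write $u_{\le M}=P_{\le M}(\chi u_{\le K})+P_{\le M}((1-\chi)u_{\le K})$, and use \eqref{coercive}. The second piece has energy $O(O_K)$, so it contributes $O(O_K)$ to $Q_M$. For the first piece, $\Gamma\chi$ is bounded and $\|[\Gamma,P_{\le M}]g\|_2\lesssim M^{-1}\|\partial g\|_2$. This proves the first bound.

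For the second, note that $U_M\lesssim\omega_M*|u_{\le K}|$. Apply Lemma \ref{amp} with the spherical foliation to $\chi u_{\le K}$, and the $L^6$ bound to $(1-\chi)u_{\le K}$.
\end{proof}

\subsection{The Induction}
\begin{proposition}\label{induction}
There are dyadic numbers $B\ge2$, $K_0\le1$ and a time $T_0$ such that, with $K_j=K_0B^{-j}$ and $T_j=T_0B^{2j}$,
\begin{equation}\label{claim}
Q_{K_j}(t)\le K_j\qquad\text{for all }t\ge T_j,\ j\ge0.
\end{equation}
\end{proposition}

We choose $B$ large, then $\delta$ small, then $K_0$ small, and finally $T_0\ge\max\{6R_0,K_0^{-2}\}$. By \eqref{base} and Lemma \ref{compare}, we can take $T_0$ so large that for $t\ge T_0$
\[
Q_\infty+O_\infty\le K_0\qquad\text{and}\qquad Q_M\le K_0\ \text{ for all }M\ge K_0/2.
\]
This gives \eqref{claim} for $j=0$.

Assume \eqref{claim} up to the index $j$, and let $K=K_{j+1}$. By Lemma \ref{compare} and \eqref{ext},
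\begin{equation}\label{start}
Q_K(t)\le C_2BK\qquad\text{for }t\ge T_j,
\end{equation}
where $C_2$ does not depend on $B$. From now on implicit constants may depend on $B$, but not on $j$, $K_0$ or $T_0$.

Apply Lemma \ref{compare} with the nearest admissible $K_i$, $i\le j$, or with $K=\infty$. For $t\ge T_j$ this gives
\begin{align}
Q_M&\lesssim M&&(M\ge K/4),\label{H1}\\
U_M&\lesssim M^{1/2}\min\{K_0,\max(M,K)\}^{0.499}&&(M\le M_0).\label{H2}
\end{align}
Since $6.6\nu<0.495$ and $K_0$ is small, \eqref{suff} holds for $K^{6.6}<M<M_0$. So Proposition \ref{freq} applies on $[T_j,\infty)$ with $K_*=K^{6.6}$.

Choose a dyadic $L\sim K^{2.85}$. Since $6.6\cdot1.48>2.85\cdot3.4$, we obtain on $[T_j,\infty)$
\begin{equation}\label{H3}
Y(N)\lesssim1+(L/N)^{3.4},\qquad\|u_{\le L}\|_{L^\infty_{t,x}}^\beta\lesssim K^{1.924\beta}\le K^{1.57}.
\end{equation}
In particular, for $N\ge L$,
\begin{equation}\label{str}
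\|u_N\|_{L^qL^\infty}^q\lesssim N^{q/2-1},\qquad\|u_N\|_{L^\infty_{t,x}}\lesssim N^{1/2}\min\{1,\max(N,K)\}^{0.499}.
\end{equation}

Fix $T\ge T_j$ and $J=[T,B^2T]$. Let $v=u_{\le K}$, $w=u-v$ and $P=P_{\le K}$. Define
\[
\Z f=T^{-2}\chi\mathbf V(\chi f)=\sum_{i=0}^3c^i\partial_if+cf.
\]
The coefficients $c^i$ and $Tc$ are bounded and smooth at scale $T$ on $J\times\R^3$.

\begin{lemma}\label{comm}
$\displaystyle\Big|\iint_{J\times\R^3}\big(PF(u)-F(v)\big)\Z v\Big|\lesssim K^{1.04}$.
\end{lemma}

Assuming the lemma, integrate \eqref{conf} for $g=\chi v$ over $J$. By \eqref{eqg}, \eqref{ext} and \eqref{start},
\[
Q_K(B^2T)\le C_2B^{-3}K+C_B\big(\delta K+K^{1.04}\big).
\]
With our order of choices the right side is at most $K$. Since $T\ge T_j$ was arbitrary, this proves \eqref{claim} for $j+1$. It remains to prove the lemma.

\subsection{Proof of Lemma \ref{comm}}
All norms are taken on $J\times\R^3$. We have $KT\gtrsim T^{1/2}$. Multiplication by the coefficients of $\Z$ therefore preserves localization at any frequency $N\gtrsim K$, up to errors $O_k((NT)^{-k})$. Pairing these errors with $F(u)$ or $F(v)$, which are bounded in $L^\infty L^{(p+1)/p}$, gives $O(K^2)$ in total. We omit them.

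Put $\mathcal R=F(u)-F(v)-F'(v)w$. The integral equals $-I_1+I_2+I_3$, where
\[
I_1=\iint F(u)(1-P)\Z v,\qquad I_2=\iint F'(v)w\,\Z v,\qquad I_3=\iint\mathcal R\,\Z v.
\]

\paragraph{Step 1: frequencies above $L$} Let $W=L^{p-1}_tL^{5(p-1)}_x$. For $N>L$, \eqref{str} gives
\[
\|u_N\|_W^{p-1}\le\int\|u_N\|_2^{2/5}\|u_N\|_\infty^{p-7/5}dt\lesssim N^{(p-4.2)/2}\min\{1,\max(N,K)\}^{0.67}.
\]
Since $0.275\le(p-4.2)/2\le0.4$, summation yields
\begin{equation}\label{W}
\Big(\sum_{L<N\le2M}\|u_N\|_W\Big)^{p-1}\lesssim\max(M,K)^{0.94}.
\end{equation}

\paragraph{Step 2: a pairing estimate} Let $N\ge K/2$, and let $\zeta$ be $\Z u_N$ or $(1-P)\Z u_N$, localized to frequency $\sim N$. By \eqref{H3}, by \eqref{H1} and by Bernstein's inequality,
\[
\|h^{1/2}\zeta\|_{L^2_{t,x}}\lesssim\NN_N(h)^{1/2},\qquad\|\zeta\|_{L^\infty L^{10/3}}\lesssim N^{3/5}N^{1/2}=N^{1.1}.
\]
By Lemma \ref{tail},
\[
\Big|\iint D_M\zeta\Big|\lesssim\theta_{M,N}\iint U_M^{p-1}\tilde u_M|\zeta|,\qquad\theta_{M,N}=\min\{1,(M/N)^{p-1}\}.
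\]

If $M\le L$, apply the Cauchy--Schwarz inequality with the weight $U_M^{p-1}$. By \eqref{global}, \eqref{um} and \eqref{H3}, the result is at most
\[
C(M/N)^{3.48}M^{-0.07}(L/M)^{3.4}.
\]
The sum over $M\le L$ and $N\ge K/2$ is $O(K^2)$.

If $M>L$, use $U_M\le\omega_M*|u_{\le L}|+\omega_M*|u_{\le2M}-u_{\le L}|$. For the first term, take its $(p-1)$-th power as the weight $h$. Then $[h]_\infty\lesssim K^{1.57}$ by \eqref{global} and \eqref{H3}, and we get
\[
C\theta_{M,N}(NM)^{0.265}M^{-1}K^{1.57}.
\]
The sum over $M$ and over $N\ge K/2$ is $O(K^{1.1})$.

For the second term, use \eqref{W} and H\"older's inequality with the spaces $L^1L^5$, $L^\infty L^2$ and $L^\infty L^{10/3}$. We get
\[
C\theta_{M,N}\max(M,K)^{0.94}M^{-1}N^{1.1}.
\]
The sum is $O(K^{1.04})$ in each of two ranges: $N\sim K$ with $M$ arbitrary, and $M\le K\le N$. Therefore
\begin{equation}\label{pair}
\sum_{N\in\{K/2,K\}}\Big|\iint F(u)(1-P)\Z u_N\Big|+\sum_{N>K}\Big|\iint F(v)\Z u_N\Big|\lesssim K^{1.04}.
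\end{equation}

\paragraph{Step 3: the terms $I_1$ and $I_2$} The function $(1-P)\Z u_{\le K/4}$ is negligible. So \eqref{pair} bounds $I_1$.

In $I_2$ write $F'(v)\partial_iv=\partial_iF(v)$ and integrate by parts in space-time:
\[
I_2=-\sum_{N>K}\iint F(v)\Z u_N+O\Big(\sup_{t\in J}\int|v|^p|w|\,dx\Big).
\]
The error contains the boundary terms and the terms with coefficients $O(1/T)$. By \eqref{H1}, \eqref{H2} and \eqref{ext},
\[
\int|v|^p|w|\le\|v\|_\infty^{(p-1)/2}\|v\|_{p+1}^{(p+1)/2}\|w\|_2\lesssim K^{1.87}K^{1/2}K^{-1}.
\]
Together with \eqref{pair}, this gives $|I_2|\lesssim K^{1.04}$.

\paragraph{Step 4: the term $I_3$} By Taylor's formula and Young's inequality,
\[
|\mathcal R|\lesssim|u_{\le L}|^{p-2}w^2+|v-u_{\le L}|^{p-1}|w|+|w|^p.
\]
Telescoping gives
\[
|w|^p\lesssim\sum_{M>K}\big(|u_{\le M}-v|+|u_{\le M/2}-v|\big)^{p-1}|u_M|.
\]
We also have $\|\Z v\|_{L^\infty L^{10/3}}\lesssim K^{1.1}$. By \eqref{W}, the last two terms in the bound for $\mathcal R$ contribute at most
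\[
C\sum_{M>K}M^{0.94}M^{-1}K^{1.1}\lesssim K^{1.04}.
\]

For the first term we use $h=|u_{\le L}|^{p-2}|\Z v|$ as a weight. This requires a bound for $\|\Z v\|_c$. Clearly $\|v\|_c\lesssim1$ and $\|\nabla^kv\|_c\lesssim K^k$. The function $PF(u)$ is bounded by $CK^{3p/(p+1)}$, and by \eqref{flux} it is bounded in $L^{(p+1)/p}$ on every cone. Hence
\[
\|PF(u)\|_c\lesssim K^{3(p-1)/(p+1)}\le K^{1.95}.
\]
The equation gives $\|v_{tt}\|_c\lesssim K^{1.95}$. By Taylor's formula in time and translation invariance,
\[
\|v_t\|_c\lesssim K\|v\|_c+K^{-1}\|v_{tt}\|_c\lesssim K^{0.95}.
\]
So $\|\Z v\|_c\lesssim K^{0.95}$. H\"older's inequality on cones and \eqref{H3} give $[h]_\infty\lesssim K^{1.57+0.95}$. By \eqref{global} and \eqref{um},
\[
\iint hw^2\lesssim[h]_\infty\Big(\sum_{M>K}M^{0.265-1}\Big)^2\lesssim K^{2.52-1.47}=K^{1.05}.
\]
This proves Lemma \ref{comm}, and with it Proposition \ref{induction}. \qed

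\section{Completion of the Proof}

By the local theory and time reversal, it suffices to prove $u\in S([T_0,\infty))$. Constants may now depend on $u$. On $J_j=[T_j,T_{j+1}]$ we split
\[
u=u_{\le K_j}+\sum_{N>K_j}u_N.
\]

For the first piece we have $|J_j|\lesssim K_j^{-2}$. By \eqref{claim}, \eqref{ext} and \eqref{H2},
\[
\|u_{\le K_j}\|_{p+1}^{p+1}\lesssim K_j,\qquad\|u_{\le K_j}\|_\infty\lesssim K_j^{0.999}.
\]
Since $2(p-1)=(p+1)+(p-3)$,
\[
\sum_j\|u_{\le K_j}\|_{S(J_j)}^{2(p-1)}\lesssim\sum_jK_j^{-2}\,K_j\,K_j^{0.999(p-3)}\lesssim\sum_jK_j^{0.7}<\infty.
\]

A given frequency $N$ occurs in the second piece exactly when $t\ge T_{j(N)}$, where $j(N)$ is the first index with $K_j<N$. The bounds \eqref{str} hold on the whole interval $[T_{j(N)},\infty)$. On that interval
\[
\|u_N\|_S^{2(p-1)}\le\|u_N\|_{L^\infty L^2}^2\|u_N\|_{L^\infty_{t,x}}^{2p-4-q}\|u_N\|_{L^qL^\infty}^q\lesssim N^{-d}\min\{1,N\}.
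\]
Since $0<d<1$, these $S$ norms are summable over all dyadic $N$. Hence $u\in S([T_0,\infty))$, and Theorem \ref{main} follows. \qed

\begin{thebibliography}{99}
\bibitem{allard} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{brenner} P. Brenner, On scattering and everywhere defined scattering operators for nonlinear Klein--Gordon equations, J. Differential Equations 56 (1985).
\bibitem{ck} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{ckstt} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{dodsonmass} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).
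\bibitem{dodsonradial} B. Dodson, Global well-posedness for the radial, defocusing, nonlinear wave equation for $3<p<5$, arXiv:1810.02879.
\bibitem{dodsonbesov} B. Dodson, Global well-posedness of the energy subcritical nonlinear wave equation with initial data in a critical space, arXiv:2108.03224.
\bibitem{dlmm} B. Dodson, A. Lawrie, D. Mendelson and J. Murphy, Scattering for defocusing energy subcritical nonlinear wave equations, arXiv:1810.03182.
\bibitem{gvnls} J. Ginibre and G. Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, J. Math. Pures Appl. 64 (1985).
\bibitem{gvconf} J. Ginibre and G. Velo, Conformal invariance and time decay for nonlinear wave equations II, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 47 (1987).
\bibitem{gvstr} J. Ginibre and G. Velo, Generalized Strichartz inequalities for the wave equation, J. Funct. Anal. 133 (1995).
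\bibitem{hormander} L. H\"ormander, Lectures on Nonlinear Hyperbolic Differential Equations, Springer, 1997.
\bibitem{kv} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, arXiv:1001.1761.
\bibitem{ls} H. Lindblad and C. D. Sogge, On existence and scattering with minimal regularity for semilinear wave equations, J. Funct. Anal. 130 (1995).
\bibitem{serre} D. Serre, Compensated integrability. Applications to the Vlasov--Poisson equation and other models in mathematical physics, arXiv:1803.02641.
\bibitem{shen13} R. Shen, On the energy subcritical, nonlinear wave equation in $\R^3$ with radial data, Anal. PDE 6 (2013).
\bibitem{shen15} R. Shen, Bounded solutions to an energy subcritical non-linear wave equation on $\R^3$, arXiv:1508.04892.
\bibitem{shen19} R. Shen, Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation, arXiv:1910.09805.
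\bibitem{shen20} R. Shen, Exterior scattering of non-radial solutions to energy subcritical wave equations, arXiv:2009.13991.
\bibitem{strauss} W. A. Strauss, Decay and asymptotics for $\Box u=F(u)$, J. Funct. Anal. 2 (1968).
\bibitem{suzhao} Q. Su and Z. Zhao, Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$, arXiv:2609.24830.
\bibitem{tao} T. Tao, Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions, Dyn. Partial Differ. Equ. 3 (2006).
\bibitem{yang} S. Yang, Global behaviors of defocusing semilinear wave equations, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\end{thebibliography}

\end{document}
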